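\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Rational curves and flops on CY $3$-folds]
{Uniform bounds for rational curves and flops \\ on some Calabi--Yau threefolds}
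\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi--Yau $3$-fold with $c_3(X)\neq 0$ on which every non-zero effective divisor is big.
We prove that the number of faces of its K\"ahler cone is bounded by an absolute constant.
We also prove that a Calabi--Yau $3$-fold of Picard number one and large degree $d$ has at most $3\cdot 10^9$ rational curves of degree at most $d^{1/3}/60$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a Calabi--Yau $3$-fold (CY $3$-fold for short) we mean a smooth complex projective $3$-fold $X$ with $K_X\sim 0$ and $H^1(X,\cO_X)=0$.
Their boundedness is a long-standing problem.
Sano \cite{Sano} obtained boundedness results for CY varieties lying as anticanonical divisors in a larger variety, and fibered CY $3$-folds are bounded by \cite{EFGMS}.
In both cases, the extra structure provides divisors of small degree.

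We study CY $3$-folds for which no such structure is given.
Let us call $X$ \emph{divisorially simple} if every non-zero effective divisor on $X$ is big.
By the $3$-fold MMP and abundance, this means that no minimal model of $X$ has a fibration or a divisorial contraction.
All CY $3$-folds of Picard number one are divisorially simple.
We prove the following uniform form of the finiteness predicted by Morrison's cone conjecture.

\begin{thm}\label{thm:faces}
There is an absolute constant $N$ with the following property.
If $X$ is a divisorially simple CY $3$-fold with $c_3(X)\neq 0$, then $\Nef(X)$ is a rational polyhedral cone with at most $N$ faces.
In particular, $X$ has at most $N$ birational contractions onto normal projective varieties, and these nef cones have finitely many combinatorial types.
\end{thm}

Xu \cite{Xu} recently bounded the Hodge numbers of all CY $3$-folds, hence the dimension of $\Nef(X)$.
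This does not bound the number of faces.
A proof of the cone conjecture in dimension $3$ has been proposed by Li (see \cite[Section 6]{JS}).
That conjecture concerns one variety at a time, whereas the $3$-folds in Theorem \ref{thm:faces} are not known to be birationally bounded.
We use neither result.

The main step is a count of rational curves.
On a K3 surface of large degree, the number of rational curves of small degree is bounded by an absolute constant (Miyaoka \cite{Miy09}, Rams--Sch\"utt \cite{RS}).
We obtain an analogue in dimension $3$.

\begin{thm}\label{thm:rankone}
Let $X$ be a CY $3$-fold of Picard number one, $H$ an ample generator of $\Pic X$ modulo torsion and $k \in \bZ_{>0}$.
If $H^3\ge \max\{1400,60k\}^3$, then $X$ contains at most $3\cdot 10^9$ rational curves $C$ with $H\cdot C\le k$.

Thus, for each $k$, the CY $3$-folds of Picard number one with more than $3\cdot 10^9$ rational curves of degree at most $k$ form a bounded family.
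\end{thm}

The curves may be singular and may meet each other, and $X$ need not be general in moduli.
The constants are not optimized.
We do not settle the boundedness of CY $3$-folds, and we cannot treat $c_3=0$ or rigid divisors in Theorem \ref{thm:faces} (see Section \ref{sec:problems}).

In the proof, we rescale a polarization to a $\bQ$-divisor $L$ of volume about $1$ and look for estimates independent of its denominator.
In Section \ref{sec:positivity}, assuming that $X$ has no surface of small $L$-degree, we show that $\Omega_X$ twisted by $39L$ is nef outside finitely many curves.
The tool is a determinant of jets at two colliding points.
In Section \ref{sec:count}, we show that each rational curve of small degree contributes a definite amount to $h^1(\Sym^j\Omega_X\otimes\cO(40jL))$, and we bound the total by Yau's metric.

Counting rational curves by their effect on symmetric differentials is a known idea for surfaces (cf.\ \cite{Miy84}, \cite{BdO}).
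Scale-invariant estimates along the diagonal of $X\times X$ also occur in \cite{Xu} and in the work on abundance \cite{OAI}, and they influenced our approach.

\section{Positivity of the cotangent bundle outside finitely many curves}\label{sec:positivity}

We follow the notation in \cite{Laz}.

\begin{defn}
An ample $\bQ$-divisor $L$ on a CY $3$-fold $X$ is \emph{normalized} if $1\le L^3\le 1.01$.
A prime divisor $S\subset X$ is \emph{small} for $L$ if $L^2\cdot S<1400$.
\end{defn}

In Sections \ref{sec:positivity} and \ref{sec:count}, we let $X$ be a divisorially simple CY $3$-fold and $L$ a normalized $\bQ$-divisor with no small prime divisor.

\begin{prop}\label{prop:seshadri}
The Seshadri constant satisfies $\epsilon(L;x)\ge 1/3$ for a very general $x\in X$.
\end{prop}

\begin{proof}
By \cite[Theorem 3.1]{EKL}, we have $\epsilon(L;x)\ge\alpha$ at a very general point if $L^r\cdot Y\ge (r\alpha)^r$ for all $r \ge 1$ and all $r$-dimensional subvarieties $Y$ through a very general point.
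For $\alpha=1/3$ and $r=2,3$, this holds by assumption.
For $r=1$, we adapt an argument of Nadel \cite{Nadel} and Campana \cite{Campana}.

A curve through a very general point is numerically equivalent to the members of a covering family.
By normalizing the family, cutting down its base and shrinking it, we get a smooth projective family $p\colon\cC\to T$ of connected curves over a smooth surface $T$ and a morphism $q\colon\cC\to X$ which is \'etale at the generic point of each fiber and maps each fiber birationally onto its image $C_t$.
We have to show that $\delta:=L\cdot C_t\ge 1/3$.

For $D\in|kL|$ and $y\in C_t$, we have
\begin{equation}\label{eq:product}
\mult_{C_t}D\ge \mult_yD-k\delta .
\end{equation}
Indeed, $q^*D$ vanishes to order $m:=\mult_{C_t}D$ along $p^{-1}(t)$.
The conormal bundle of this fiber is trivial, so the leading term of $q^*D$ is a non-zero tuple of sections of a line bundle of degree $k\delta$.
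Hence $q^*D$ has multiplicity at most $m+k\delta$ at each point of the fiber.

Take an irreducible curve $B\subset T$ and let $S$ be the closure of $q(p^{-1}(B))$.
The surface $S$ is big, so it meets every $C_t$.
The set $S\setminus q(p^{-1}(B))$ has dimension at most $1$, while $\dim T=2$ and $\dim B=1$.
By counting dimensions, either some point of this set lies on infinitely many $C_t$, or some $C_s$ with $s\in B$ meets infinitely many $C_t$.
Let $x$ be that point in the first case and any point of $C_s$ in the second.

Since $L^3\ge1$, for large and divisible $k$ there is $D\in|kL|$ with $\mult_xD\ge 0.99k$.
By applying (\ref{eq:product}) at most twice, the closed set where $\mult D\ge(0.99-2\delta)k$ contains infinitely many curves, hence a surface.
Intersecting with $L^2$ gives $1400(0.99-2\delta)\le 1.01$. Thus $\delta>1/3$.
\end{proof}

Let $\pi\colon P:=\bP(\Omega_X)\to X$ be the bundle of rank one quotients of $\Omega_X$, that is, of tangent directions.
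Let $\xi$ be its tautological class. We write $L$ also for $\pi^*L$.
Note that $K_P=-3\xi$.

\begin{prop}\label{prop:wronskian}
There are positive integers $e,b$ with $b\le 29e$ and $bL$ Cartier, a linear system $\Lambda\subset|e\xi+bL|$ and a closed set $\Sigma\subset X$ of dimension at most $1$ with the following property.
For each $p\in P\setminus\pi^{-1}(\Sigma)$, some $D\in\Lambda$ satisfies $\mult_pD\le e/12$.
\end{prop}

\begin{proof}
Let $j$ be large and divisible, and put $M:=7jL$.
Let $J_r$ be the bundle of jets of order $<r$ of sections of $M$.
It has rank $n_r=\binom{r+2}{3}$, and $\det J_r\simeq\cO(n_rM)$ since $K_X\sim0$.
Put
\[
e:=\sum_{i=0}^{j-1}(i+1)(j-i)^2,\qquad b:=14jn_j .
\]

\begin{claim}
There is a surjection $\psi\colon\pi^*\bigwedge^{2n_j}J_{2j}\to\cO_P(e\xi+bL)$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $s_1,\dots,s_{2n_j}$ be sections of $M$ on an open set $U$.
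The determinant of their jets of order $<j$ at two points $x,y$ is a section $F(x,y)$ of $\det J_j\boxtimes\det J_j$ on $U\times U$.

Trivialize $M$, take local coordinates $(z_1,z')=(z_1,z_2,z_3)$ centered at $x$, and let $y=(\tau,0,0)$.
Write a section as $\sum_\beta f_\beta(z_1)z'^{\beta}$.
Its two jets consist of the jets of order $<l:=j-|\beta|$ of $f_\beta$ at $0$ and $\tau$, for $|\beta|<j$.
These depend only on the remainder of $f_\beta$ modulo $z_1^l(z_1-\tau)^l$, a polynomial of degree $<2l$ which is holomorphic in $\tau$.
The linear map from such polynomials to their Taylor coefficients of order $<l$ at $0$ and $\tau$ has determinant $\pm\tau^{l^2}$.
At $\tau=0$, the remainder is the Taylor polynomial of $f_\beta$. Therefore
\[
F(x,y)=\pm\tau^e(\sigma+O(\tau)),
\]
where $\sigma$ is the determinant of the coefficients, in $s_1,\dots,s_{2n_j}$, of the $2n_j$ monomials $z_1^az'^{\beta}$ with $a+2|\beta|<2j$.

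After a linear change of coordinates, this applies to every tangent direction.
Thus $F$ vanishes to order at least $e$ on the diagonal, and its term of order $e$ is a section of $\Sym^e\Omega_X\otimes\cO(2n_jM)$.
The value of this section at a point of $\pi^{-1}(x)$ is a non-zero alternating form in the jets of order $<2j$ of the $s_i$ at $x$.
Since $J_{2j}$ has local frames consisting of jets of sections, this defines $\psi$.
\end{proof}

Since $2/7<1/3$, Proposition \ref{prop:seshadri} and \cite[Theorem 5.1.17]{Laz} show that $H^0(X,M)$ generates $J_{2j}$ at some point for $j\gg0$.
Choose $V\subset H^0(X,M)$ such that $\phi\colon V\otimes\cO_X\to J_{2j}$ is generically an isomorphism.
Let $W\in|7jn_{2j}L|$ be the divisor of $\det\phi$.

By the Laplace expansion, the cokernel of $\bigwedge^{2n_j}\phi$ is killed by the local equation of $W$.
Hence the base ideal of the linear system $\Lambda$ given by $\psi(\bigwedge^{2n_j}V)$ contains $\cO_P(-\pi^*W)$.
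So, for each $p$, some $D\in\Lambda$ has $\mult_pD\le\mult_{\pi(p)}W$.
We put
\[
\Sigma:=\{x\in X\mid\mult_xW>e/12\}.
\]
As $j\to\infty$, we have $e\sim j^4/12$, thus $b/e\to28$ and $7jn_{2j}/e\to112$.
For $j \gg 0$, we get $b \le 29e$, and each coefficient of $W$ is at most
$L^2\cdot W/1400\le 114e/1400<e/12$.
Hence $\Sigma$ contains no surface.
\end{proof}

Let $\gamma\colon\Gamma\to P$ be a non-constant morphism from a smooth projective curve.
We put
\[
u(\gamma):=-\mu_{\min}(\gamma^*\pi^*\Omega_X)\ge0,
\]
where $\mu_{\min}$ and $\mu_{\max}$ denote the extreme Harder--Narasimhan slopes.

\begin{prop}\label{prop:leading}
Let $D$ be an effective divisor on $P$ with multiplicity $m$ at a general point of $\gamma(\Gamma)$.
For distinct points $p_1,\dots,p_l\in\gamma(\Gamma)$, we have
\[
\deg\gamma^*D+3m\,u(\gamma)\ \ge\ \sum_{i}(\mult_{p_i}D-m)\deg\gamma^{-1}(p_i)\ \ge\ 0,
\]
where $\gamma^{-1}(p_i)$ is the scheme-theoretic fiber.
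\end{prop}

\begin{proof}
Write $u=u(\gamma)$.
The bundle $\gamma^*\pi^*\Omega_X$ has rank $3$ and degree $0$, so its maximal slope is at most $2u$.
Its quotient $\gamma^*\cO(\xi)$ has degree at least $-u$.
Since $\Omega_{P/X}\subset\pi^*\Omega_X(-\xi)$, we obtain $\mu_{\max}(\gamma^*\Omega_P)\le3u$.

The partial derivatives of order $m$ of the local equations of $D$ define a non-zero section of $\gamma^*(\Sym^m\Omega_P\otimes\cO(D))$.
It vanishes on the divisor $\sum(\mult_{p_i}D-m)\gamma^{-1}(p_i)$.
The degree of this divisor is at most the maximal slope of the bundle, which is at most $3mu+\deg\gamma^*D$.
\end{proof}

\begin{prop}\label{prop:nef}
Let $\nu\colon\Gamma\to X$ be a finite morphism from a smooth projective curve with $\nu(\Gamma)\not\subset\Sigma$.
Then $\mu_{\min}(\nu^*\Omega_X)\ge-39\deg\nu^*L$ and $\mu_{\min}(\nu^*T_X)\ge-78\deg\nu^*L$.
\end{prop}

\begin{proof}
The number $u_0:=-\mu_{\min}(\nu^*\Omega_X)/\deg\nu^*L$ is unchanged by finite covers of $\Gamma$.
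Let $\gamma$ be a lift to $P$ of such a cover.
By Proposition \ref{prop:wronskian}, some $D\in\Lambda$ has multiplicity at most $e/12$ at a general point of its image.
Proposition \ref{prop:leading} gives
\[
\frac{\deg\gamma^*\xi}{\deg\gamma^*L}\ge-29-\frac{u_0}{4}.
\]
The infimum of the left side over all $\gamma$ is $-u_0$, since a $\bQ$-twisted bundle on a curve is nef if and only if $\mu_{\min}\ge0$ (cf.\ \cite[Section 6.4]{Laz}).
Thus $u_0\le116/3<39$.
The second inequality follows from $\mu_{\max}(\nu^*\Omega_X)\le-2\mu_{\min}(\nu^*\Omega_X)$.
\end{proof}

\section{Finiteness of rational curves of small degree}\label{sec:count}

The following is our main estimate.

\begin{thm}\label{thm:count}
Let $X$ be a divisorially simple CY $3$-fold and $L$ a normalized $\bQ$-divisor with no small prime divisor.
\begin{enumerate}
\item[(i)] We have $c_2(X)\cdot L\le10^4$.
\item[(ii)] We have $|c_3(X)|\le400\,c_2(X)\cdot L$.
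\item[(iii)] The number of rational curves $C\subset X$ with $L\cdot C\le1/60$ is at most $3\cdot10^5\,c_2(X)\cdot L$, hence at most $3\cdot10^9$.
\end{enumerate}
\end{thm}

\begin{proof}
We write $c_i=c_i(X)$. On $P$, we have
\begin{equation}\label{eq:segre}
\xi^2\cdot L^3=L^3,\qquad \xi^3\cdot L^2=0,\qquad \xi^4\cdot L=-c_2\cdot L,\qquad \xi^5=-c_3 .
\end{equation}
Let $C_1,\dots,C_n$ $(n\ge0)$ be distinct rational curves with $L\cdot C_i\le1/60$.
Let $S$ be a general member of a very ample multiple of $L$.
Then $S$ is smooth, $S\cap\Sigma$ is finite, and $S$ meets $\bigcup C_i$ transversally at smooth points.
Put $P_S:=\pi^{-1}(S)$.

By Proposition \ref{prop:nef}, the class $\xi+39L$ is nef on $P_S$.
Thus $0\le(\xi+39L)^4\cdot L=6\cdot39^2L^3-c_2\cdot L$, which gives (i).
We also see that
\[
A:=\xi+40L
\]
is ample on $P_S$. We shall estimate $h^1(P,jA)$ from both sides for large and divisible $j$.

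Let $\nu_i\colon\bP^1\to X$ be the normalization of $C_i$, and let $\cO(-u_i)$ be a summand of $\nu_i^*\Omega_X$ of the least degree.
It defines a lift $\gamma_i\colon\bP^1\to P$ which is birational onto its image $\Gamma_i$, with $u(\gamma_i)=u_i$ and $\xi\cdot\Gamma_i=-u_i$.
The image of $\nu_i^*\Omega_X\to\Omega_{\bP^1}$ has degree between $-u_i$ and $-2$, so $u_i\ge2$.
It is contained in the image of $\gamma_i^*\Omega_P\to\Omega_{\bP^1}$.
Hence the kernel $N_i$ of the latter map has rank $4$ and
\begin{equation}\label{eq:conormal}
\deg N_i\le K_P\cdot\Gamma_i+u_i=4u_i .
\end{equation}
For every $D\in\Lambda$, Proposition \ref{prop:leading} gives
\begin{equation}\label{eq:mult}
\mult_{\Gamma_i}D\ge e\,\frac{u_i-29/60}{3u_i}>\frac e4 .
\end{equation}

Let $\tilde P_S\to P_S$ be the blow-up of the finite set $\Theta:=P_S\cap\bigcup\Gamma_i$, and let $E$ be its exceptional divisor.

\begin{claim}\label{claim:ample}
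The class $A-\frac17E$ is ample on $\tilde P_S$.
\end{claim}

\begin{proof}[Proof of Claim]
Since $A-\epsilon E$ is ample for $0<\epsilon\ll1$, it suffices to show that $A-\frac16E$ is nef.
This amounts to
\[
A\cdot\Gamma\ge\frac16\sum_{p\in\Theta}\mult_p\Gamma
\]
for each irreducible curve $\Gamma\subset P_S$.
A fiber $\bP^2$ of $\pi$ contains at most one point of $\Theta$, so this is clear if $\Gamma$ lies in a fiber.
Otherwise $\pi(\Gamma)\not\subset\Sigma$, and some $D\in\Lambda$ has multiplicity at most $e/12$ along $\Gamma$.
We apply Proposition \ref{prop:leading} to the normalization of $\Gamma$.
By Proposition \ref{prop:nef} and (\ref{eq:mult}), we get
\[
\Bigl(\xi+29L+\frac{3\cdot39}{12}L\Bigr)\cdot\Gamma\ \ge\ \Bigl(\frac14-\frac1{12}\Bigr)\sum_{p\in\Theta}\mult_p\Gamma .
\]
The left side is at most $A\cdot\Gamma$.
\end{proof}

Let $\cI_i^{(q)}\subset\cO_P$ be the ideal of functions vanishing to order at least $q$ at the generic point of $\Gamma_i$.
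Let $Z\subset P$ be the subscheme defined by $\cI:=\bigcap_i\cI_i^{(j/7)}$.

\begin{claim}\label{claim:vanishing}
For large and divisible $j$, we have $H^2(P,\cI(jA))=0$ and $H^2(P,jA)=0$.
\end{claim}

\begin{proof}[Proof of Claim]
The scheme $Z$ has no embedded point and $P_S$ meets the $\Gamma_i$ transversally.
So $\cI\otimes\cO_{P_S}$ is the $(j/7)$-th power of the ideal of $\Theta$.
By Claim \ref{claim:ample} and the Fujita vanishing \cite[Theorem 1.4.35]{Laz}, for $j\gg0$ and all $r\ge0$, we have
\[
H^1\bigl(P_S,\cI(jA+rP_S)|_{P_S}\bigr)=H^1\bigl(\tilde P_S,\,j(A-\tfrac17E)+rP_S\bigr)=0 .
\]
Hence $H^2(P,\cI(jA))$ injects into $H^2(P,\cI(jA+rP_S))$ for all $r\ge0$.
For $r\gg0$, the latter is $H^0(X,R^2\pi_*\cI(jA)\otimes\cO(rS))$.
This is zero since $R^2\pi_*\cO_P(jA)=0$ and $Z$ is finite over $X$.
The second vanishing is the case $n=0$.
\end{proof}

\begin{claim}\label{claim:local}
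For large and divisible $j$, we have $\chi(Z,jA)\le-nj^5/(24\cdot7^4)$.
\end{claim}

\begin{proof}[Proof of Claim]
A section of $\cI_i^{(q)}$ vanishes to order at least $q$ at every point of $\Gamma_i$.
Taking the Taylor term of order $q$ defines an injection
\[
\cI_i^{(q)}/\cI_i^{(q+1)}\hookrightarrow\gamma_{i*}\Sym^q\gamma_i^*\Omega_P .
\]
At the generic point, the image equals the subbundle $\Sym^qN_i$.
So the image lies in $\gamma_{i*}\Sym^qN_i$, with a cokernel of finite length.
For $q<j/7$ and $j \ge 21$, by (\ref{eq:conormal}), $A\cdot\Gamma_i\le-u_i+2/3$ and $u_i\ge2$, we obtain
\[
\chi\bigl((\cI_i^{(q)}/\cI_i^{(q+1)})(jA)\bigr)
\le\binom{q+3}{3}\Bigl((q-j)u_i+\frac{2j}{3}+1\Bigr)\le-j\binom{q+3}{3}.
\]
The sheaf $\cO_Z$ embeds in $\bigoplus_i\cO_P/\cI_i^{(j/7)}$ with a cokernel of finite length.
We conclude by summing over $i$ and $q$, since $\sum_{q<j/7}\binom{q+3}{3}\ge(j/7)^4/24$.
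\end{proof}

By Claim \ref{claim:vanishing}, the map $H^1(P,jA)\to H^1(Z,jA)$ is surjective.
Thus Claim \ref{claim:local} gives
\begin{equation}\label{eq:lower}
h^1(P,jA)\ge\frac{5n}{7^4}\cdot\frac{j^5}{5!}.
\end{equation}

For the upper bound, let $\omega\in c_1(L)$ be the Ricci-flat K\"ahler metric \cite{Yau}.
It induces a metric on $\cO_P(\xi)$.
At each point, its curvature is the direct sum of the Fubini--Study form $\omega_{\rm FS}$ of the fiber and a horizontal form $h$.
The $\omega$-trace of $h$ is zero by the Ricci-flatness.
So $A$ is represented by $\theta=\omega_{\rm FS}\oplus(h+40\omega)$.
Where $\theta>0$, the inequality of arithmetic and geometric means gives
\[
\theta^5=10\,\omega_{\rm FS}^2\wedge(h+40\omega)^3\le10\cdot40^3\,\omega_{\rm FS}^2\wedge\omega^3 .
\]
By Demailly's holomorphic Morse inequality \cite{Dem}, we get
\[
h^0(P,jA)\le\frac{j^5}{5!}\int_{\{\theta>0\}}\theta^5+o(j^5)\le10\cdot40^3L^3\,\frac{j^5}{5!}+o(j^5).
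\]
We have $H^q(P,jA)=0$ for $q=2$ by Claim \ref{claim:vanishing}, and for $q\ge4$ since it is a cohomology group on $X$.
By (\ref{eq:segre}), we have $A^5=10\cdot40^3L^3-200\,c_2\cdot L-c_3$. Therefore
\[
h^1(P,jA)\le h^0(P,jA)-\chi(P,jA)\le(200\,c_2\cdot L+c_3)\frac{j^5}{5!}+o(j^5).
\]
Comparing this with (\ref{eq:lower}), we obtain
\begin{equation}\label{eq:main}
\frac{5n}{7^4}\le200\,c_2\cdot L+c_3 .
\end{equation}

Finally, let $\xi'$ be the tautological class on $\bP(T_X)$.
By Proposition \ref{prop:nef}, the class $\xi'+80L$ is ample on $\bP(T_X|_S)$.
The argument with $n=0$ applies to it, and the only change in (\ref{eq:segre}) is $\xi'^5=c_3$.
This gives $0\le400\,c_2\cdot L-c_3$.
Together with (\ref{eq:main}), we get (ii) and $n\le120\cdot7^4\,c_2\cdot L$, hence (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rankone}]
Choose a rational number $\lambda\ge\max\{1400,60k\}$ such that $L:=H/\lambda$ is normalized.
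Every prime divisor $S$ satisfies $L^2\cdot S\ge H^3/\lambda^2\ge\lambda\ge1400$.
A curve with $H\cdot C\le k$ has $L\cdot C\le1/60$.
So Theorem \ref{thm:count}(iii) gives the bound.
The last statement follows since polarized CY $3$-folds of bounded degree are bounded (cf.\ \cite[Corollary 1.6]{Birkar}).
\end{proof}

\section{Nef cones with boundedly many faces}\label{sec:cone}

In this section, $X$ is a divisorially simple CY $3$-fold with $c_3(X)\ne0$.
The letters $K_1,K_2,\dots$ denote absolute positive constants.
We identify the spaces $N^1$ of all minimal models of $X$, and write $D\le D'$ if $D'-D$ is pseudo-effective.
We use the following known facts.

\begin{enumerate}
\item[(a)] Inside the big cone, $\Nef(X)$ is locally rational polyhedral, and its faces correspond to birational contractions \cite[Theorem 1.9]{Kaw}. In our case, a facet meeting the big cone gives a flopping contraction. Its exceptional curves are rational.
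\item[(b)] The flop $X^+$ of an extremal ray is smooth \cite{Kol}. As linear forms on $N^1$, we have $c_2(X^+)=c_2(X)+2\beta$, where $\beta$ is the class of a non-zero effective integral cycle supported on the flopping curves (\cite{Wil}, see also \cite[(2.1)]{LiII}).
\item[(c)] The class $c_2$ is non-negative on nef divisors \cite{Miy87}.
\item[(d)] If $F,G$ are nef on a $3$-fold and $F^3>3F^2\cdot G$, then $F-G$ is big \cite[Theorem 2.2.15]{Laz}.
\end{enumerate}

Let $D$ be a big $\bQ$-divisor and $X'$ a minimal model of $X$.
A $D$-MMP on $X'$ contracts no divisor, since all prime divisors are big.
So it consists of flops, and each of them decreases $c_2\cdot D$ by (b).
By (c), we see that $c_2(X')$ is non-negative on the pseudo-effective cone.
If $D=L$ is ample on $X$, then the MMP ends with $X$, and we get
\begin{equation}\label{eq:min}
c_2(X)\cdot L\le c_2(X')\cdot L .
\end{equation}
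For an ample $L$, we define a norm on $N^1(X)_\bR$ by
\[
\|D\|_L:=\min\{s\ge0\mid -sL\le D\le sL\}.
\]
Then $|c_2(X)\cdot D|\le\|D\|_L\,c_2(X)\cdot L$.

We first treat the polarizations which are not covered by Theorem \ref{thm:count}.

\begin{prop}\label{prop:small}
Let $L$ be normalized and assume that there is a small prime divisor $S$ for $L$.
Then $\rho(X)\le K_1$, $c_2(X)\cdot L\le K_1$, and $N^1(X)_\bZ$ has a basis $D_1,\dots,D_\rho$ with $\|D_i\|_L\le K_1$.
\end{prop}

\begin{proof}
Let $X'$ be a minimal model on which the transform $S'$ of $S$ is nef and big.
We compute intersection numbers of divisors on $X$ and $X'$ by pulling them back to a common resolution.
By the negativity lemma, a nef divisor $G'$ on $X'$ with transform $G$ on $X$ satisfies $L^2\cdot G'\le L^2\cdot G$.
Hence $L^2\cdot S'<1400$.
This gives $S\le4200L$ by (d), and $1\le S'^3\le1400^3$ by the Hodge inequality.

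By \cite[Corollary 1.6]{Birkar}, CY varieties of fixed dimension with an effective nef and big integral divisor of bounded volume are log bounded.
So the pairs $(X',S')$ lie in finitely many smooth projective families.
Since $H^2(X',\cO_{X'})=0$, we have $N^1(X')_\bZ=H^2(X',\bZ)/\text{torsion}$.
Thus, after a generically finite base change and shrinking, a basis of this lattice on the geometric generic fiber specializes to a basis on each fiber.
By Noetherian induction, we find an ample divisor $H'$ on $X'$ and a basis $D_1,\dots,D_\rho$ such that $H'\pm D_i$ is ample and the numbers
\[
\rho,\qquad H'^3,\qquad H'^2\cdot S',\qquad c_2(X')\cdot H'
\]
are bounded by an absolute constant.

Since $S'^2\cdot H'\le(S'\cdot H'^2)^2/H'^3$, we have $H'\le K_2S'$ by (d).
Hence $H'\le K_3L$ and $\|D_i\|_L\le K_3$.
It also follows that $L^2\cdot H'$ is bounded, and so is $L\cdot H'^2\le(L^2\cdot H')^2/L^3$.
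By (d), we get $L\le K_4H'$.
Now (\ref{eq:min}) gives $c_2(X)\cdot L\le K_4\,c_2(X')\cdot H'$.
\end{proof}

\begin{prop}\label{prop:polyhedral}
For all normalized $L$ and $L'$ on $X$, we have
\[
K_5^{-1}\le c_2(X)\cdot L\le K_5\qquad\text{and}\qquad L'\le K_6L .
\]
Every non-zero nef class on $X$ is big, and $\Nef(X)$ is rational polyhedral.
\end{prop}

\begin{proof}
If $L$ has no small prime divisor, then the first inequalities follow from Theorem \ref{thm:count}(i), (ii) and $c_3(X)\neq0$.
Otherwise Proposition \ref{prop:small} gives the upper bound.
The form $c_2(X)$ is non-zero, for otherwise the Ricci-flat metric is flat and $c_3(X)=0$.
So $1\le|c_2(X)\cdot D_i|\le K_1\,c_2(X)\cdot L$ for some $i$.

We apply the lower bound to a normalized multiple of $L+L'$.
Since $c_2(X)\cdot(L+L')\le2K_5$, we see that $(L+L')^3\le1.01\,(2K_5^2)^3$.
Thus $L^2\cdot L'$ is bounded, and (d) gives $L'\le K_6L$.

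It follows that the closure $\overline{\cN}$ of the set $\cN$ of normalized classes is compact.
It consists of nef classes of volume at least $1$, so the cone over it is closed and equals $\Nef(X)$.
Hence every non-zero nef class is big, and we conclude by (a).
\end{proof}

\begin{prop}\label{prop:local}
There is an absolute constant $\delta>0$ such that, for each normalized $L$, at most $K_7$ facets of $\Nef(X)$ contain a class $M$ with $\|M-L\|_L\le\delta$.
\end{prop}

\begin{proof}
Put $\delta:=\min\{1/2,\,1/(120K_5)\}$.
Take such a facet and such a class $M$, so that $\frac12L\le M\le\frac32L$.
Let $X^+$ and $\beta$ be as in (b) for this facet.
Note that $M\cdot\beta=0$ and that $\beta$ determines the facet.
If $\|D\|_L\le1$, then $\pm D\le2M$, thus
\[
|c_2(X^+)\cdot D|\le2\,c_2(X^+)\cdot M=2\,c_2(X)\cdot M\le3K_5 .
\]
We also have $|c_2(X)\cdot D|\le K_5$. Hence, for all $D$,
\begin{equation}\label{eq:beta}
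|D\cdot\beta|\le2K_5\|D\|_L .
\end{equation}

If $L$ has a small prime divisor, then $\beta$ is determined by the integers $D_i\cdot\beta$ for the basis in Proposition \ref{prop:small}.
There are at most $K_1$ of them and they are bounded by (\ref{eq:beta}).
So the number of facets is bounded.

Otherwise, (\ref{eq:beta}) gives $L\cdot\beta=(L-M)\cdot\beta\le1/60$.
A component of $\beta$ is then a rational curve of $L$-degree at most $1/60$ which determines the facet.
By Theorem \ref{thm:count}(iii), there are at most $3\cdot10^9$ such curves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faces}]
By Proposition \ref{prop:polyhedral}, the cone $\Nef(X)$ is rational polyhedral.
Fix $L_0\in\cN$. By the same proposition, $\overline{\cN}$ lies in the ball of radius $K_6$ for $\|\cdot\|_{L_0}$, and $\|\cdot\|_L\le K_6\|\cdot\|_{L_0}$ for all $L\in\cN$.

An extremal ray of $\Nef(X)$ lies on at least $\rho(X)-1$ facets and contains a point of $\overline{\cN}$.
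We apply Proposition \ref{prop:local} to a class $L\in\cN$ close to this point, and obtain $\rho(X)\le K_7+1$.

Take a maximal $(\delta/K_6)$-separated subset of $\cN$ for $\|\cdot\|_{L_0}$.
By comparing volumes of balls, it has at most $(1+2K_6^2/\delta)^{\rho(X)}$ elements.
Each facet contains some $M\in\overline{\cN}$, and $\|M-L\|_L\le\delta$ for some $L$ in this subset.
By Proposition \ref{prop:local}, the number of facets is at most
\[
K_7\,(1+2K_6^2/\delta)^{K_7+1}.
\]
Since every proper face is an intersection of facets, the number of faces is also bounded.
\end{proof}

Call a prime divisor \emph{rigid} if its Iitaka dimension is $0$.

\begin{cor}
The CY $3$-folds with $c_3\neq0$ and without rigid divisors whose nef cones have more than $N$ faces form a birationally bounded family.
\end{cor}

\begin{proof}
By Theorem \ref{thm:faces}, such a $3$-fold has a prime divisor which is not big. Its Iitaka dimension is $1$ or $2$.
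By the log abundance for $3$-folds, some minimal model has a fibration.
Fibered CY $3$-folds are bounded by \cite{EFGMS}.
\end{proof}

\section{Some examples and remaining problems}\label{sec:problems}

\begin{eg}
Theorem \ref{thm:rankone} fails for arbitrary polarizations in higher Picard number.
Let $X$ be a CY $3$-fold containing a plane $\bP^2$, and let $f\colon X\to Y$ be its contraction.
Take ample divisors $H_X$ on $X$ and $H_Y$ on $Y$.
The volume of $H_X+mf^*H_Y$ tends to infinity with $m$, while the infinitely many lines in the plane keep the same degree.
Here the plane is a small prime divisor for the normalized class.
\end{eg}

\begin{eg}
Theorem \ref{thm:faces} needs some assumption on divisors.
Let $E$ be the elliptic curve with an action of $\mu_3$ fixing the origin, and let $X$ be the crepant resolution of $E^3/\mu_3$.
Then $c_3(X)=72$, but $\Nef(X)$ has the round cone $\Nef(E^3)$ as a face.

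The analogue of Theorem \ref{thm:faces} in dimension $2$ is also false.
If the Picard lattice of a projective K3 surface has rank $2$ and contains no non-zero vector of square $0$ or $-2$, then every non-zero effective divisor is big, and both boundary rays of the nef cone are irrational.
\end{eg}

\begin{rem}
The assumption $c_3(X)\ne0$ was used only for the lower bound on $c_2(X)\cdot L$ in Proposition \ref{prop:polyhedral}.
A small rigid divisor causes a different difficulty: it may lie in $\Sigma$, and then the proof of Claim \ref{claim:vanishing} breaks down.
\end{rem}

\begin{prob}
Is there an absolute bound on the number of contractions of an arbitrary CY $3$-fold, counted up to automorphisms?
\end{prob}

\begin{thebibliography}{EFGMS}

\bibitem[Bir]{Birkar} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023), 47--105.

\bibitem[BdO]{BdO} F.~Bogomolov and B.~de Oliveira, \emph{Hyperbolicity of nodal hypersurfaces}, J. Reine Angew. Math. \textbf{596} (2006), 89--101.

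\bibitem[Cam]{Campana} F.~Campana, \emph{Une version g\'eom\'etrique g\'en\'eralis\'ee du th\'eor\`eme du produit de Nadel}, Bull. Soc. Math. France \textbf{119} (1991), 479--493.

\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985), no.~4, 189--229.

\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[EFGMS]{EFGMS} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri and R.~Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, preprint, 2025.

\bibitem[JS]{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[Kaw]{Kaw} Y.~Kawamata, \emph{On the cone of divisors of Calabi--Yau fiber spaces}, Internat. J. Math. \textbf{8} (1997), 665--687.

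\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989), 15--36.

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Li]{LiII} M.-L.~Li, \emph{Boundedness of Calabi--Yau threefolds II: Geometrically irreducible cup cubics}, arXiv:2612.44207.

\bibitem[Mi84]{Miy84} Y.~Miyaoka, \emph{The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. \textbf{268} (1984), 159--171.

\bibitem[Mi87]{Miy87} Y.~Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, Adv. Stud. Pure Math. \textbf{10} (1987), 449--476.

\bibitem[Mi09]{Miy09} Y.~Miyaoka, \emph{Counting lines and conics on a surface}, Publ. Res. Inst. Math. Sci. \textbf{45} (2009), 919--923.

\bibitem[Nad]{Nadel} A.~M.~Nadel, \emph{The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. \textbf{4} (1991), 681--692.

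\bibitem[OAI]{OAI} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 2026.

\bibitem[RS]{RS} S.~Rams and M.~Sch\"utt, \emph{24 rational curves on K3 surfaces}, Commun. Contemp. Math. \textbf{25} (2023).

\bibitem[San]{Sano} T.~Sano, \emph{On birational boundedness of some Calabi--Yau hypersurfaces}, arXiv preprint, 2021.

\bibitem[Wil]{Wil} P.~M.~H.~Wilson, \emph{Flops, Type III contractions and Gromov--Witten invariants for Calabi--Yau threefolds}, New trends in algebraic geometry, London Math. Soc. Lecture Note Ser. \textbf{264}, 1999, 465--484.

\bibitem[Xu]{Xu} K.~Xu, \emph{Picard ranks and Hodge numbers of Calabi--Yau varieties}, arXiv:2611.30618v3.

\bibitem[Yau]{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
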